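# Minimax estimation of return levels based on block maxima of a time series

Claude

*Autonomous unpublished manuscript*

**Abstract.** Extreme-value distributions are fitted to block maxima in order to estimate return levels for periods longer than the record. Existing theory describes particular estimators at a single block size. This paper determines the best polynomial rate that any estimator can achieve.

The logarithmic return level curve is modelled as a superposition of power terms, with exponents in an arbitrary compact subset of the closed right half-plane, plus a remainder. For $n$ observations and a return period $n^c$, the minimax relative error is $n^{-\kappa(c)+o(1)}$, where $\kappa(c)$ is the height of a mountain pass of a function built from harmonic measure. One penalized fit to block maxima of all sizes attains this rate for every $c\ge1$, even if the mixing coefficients are not summable. No method does better, even for independent data. We also characterize the rates that can be attained simultaneously over several models. The results give polynomial rates on a nonparametric class containing the normal, lognormal, gamma, Weibull and log-gamma laws.

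## 1. Introduction

Extreme-value statistics is used to estimate levels that have not yet been observed. From a record of length $n$, one wants the level reached about once in $T$ time units, with $T$ as large as $n$ or much larger. The *peaks-over-threshold method* extrapolates from the observations above a high threshold (Pickands, 1975). The *block maxima method* extrapolates from the maxima of consecutive blocks (Gumbel, 1958). Either way, a limiting model is fitted at a finite level, and its error is carried into the extrapolation.

For the block maxima method, the effect of this error on the standard estimators is by now well understood. Ferreira and de Haan (2015) and Dombry and Ferreira (2019) treat independent data. Bücher and Segers (2018a) show that, for strongly mixing series, the Fréchet maximum likelihood estimator behaves as under independence, up to a bias governed by a high-level condition. Later work covers sliding blocks (Bücher and Segers, 2018b) and the three-parameter likelihood (Carl, Padoan and Rizzelli, 2025). These results concern one estimator at one block size. They do not say how accurately a return level can be estimated, or whether anything is lost by reducing a time series to block maxima. Bücher and Zhou (2021) find that either of the two standard methods can have the faster rate, and they point to bias correction and the choice of the block size as open problems.

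The best possible rate is known if the tail is a power law up to a relative error $r^{-\tau}$ at return period $r$. For the tail index it is $n^{-\tau/(2\tau+1)}$; see Hall and Welsh (1984), and Drees (2001) and Novak (2014) for further lower bounds. This assumption excludes the normal, lognormal, gamma, Weibull and log-gamma laws. Special tail models have been designed for such laws (Diebolt et al., 2008), including for periods that are powers of $n$ (de Valk, 2016). To our knowledge, the published rates in these semiparametric models are logarithmic.

The aim of this paper is to find the best rate for return levels under a general description of the higher-order terms. Let $R(r)$ be the return level for period $r$. We assume that

$$\log R(r)=\beta+\int_\Sigma\frac{1-r^{-z}}{z}\,\nu(dz)+O(r^{-\tau}),\tag{1.1}$$

where the number $\beta$ and the measure $\nu$ are unknown. The compact set $\Sigma\subset\{\operatorname{Re}z\ge0\}$, which we call the *spectrum*, lists the exponents that may occur. An atom at zero contributes a multiple of $\log r$, so $\Sigma=\{0\}$ is the power-law model above. Further atoms are second- and higher-order terms. Complex exponents give log-periodic terms. A continuum of exponents reaching zero gives terms such as $\log\log r$ and $\sqrt{\log r}$, and covers all five laws just mentioned.

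The first main result, Theorems 3.4 and 4.1, is that for $T=n^c$ the minimax relative error is $n^{-\kappa(c)+o(1)}$, where

$$\kappa(c)=\inf_J\ \max_{s\in J}\Big\{c\operatorname{Re}s+\tfrac12\omega(s)\Big\}.\tag{1.2}$$

Here $J$ ranges over the paths from the line $\operatorname{Re}s=-1/2$ to the set $\Sigma\cup\{\operatorname{Re}s\ge\tau\}$. The number $\omega(s)$ is the probability that planar Brownian motion started at $s$ meets the line before the set. No regularity of $\Sigma$ is required. The upper bound uses only block maxima of a strongly mixing series. The lower bound holds for all estimators and for independent data. Thus neither serial dependence nor the reduction to block maxima changes the optimal exponent.

The formula has several consequences. Higher-order terms can be removed at no cost in the exponent exactly when their exponents to the left of $\tau$ form a set of logarithmic capacity zero. Every real spectrum allows a polynomial rate for every $c$, whereas a long imaginary segment rules this out. Moreover, return levels beyond the record can sometimes be estimated polynomially faster than the tail index. The second main result, Theorem 4.3, gives a necessary and sufficient condition for a list of rates to be attainable when the true model is one of several candidates.

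Some of the tools have precedents. Expressing minimax rates through a modulus of continuity goes back to Donoho and Liu (1991). Polyanskiy and Wu (2019) combine convex duality with complex analysis to evaluate such moduli. Our treatment of adaptation follows Lepski (1991) and the between-class modulus of Cai and Low (2005). Power laws in deterministic extrapolation were obtained by Demanet and Townsend (2019), Batenkov, Demanet and Mhaskar (2019) and, for completely monotone functions, Brown and Grabovsky (2024). Our estimator combines the fitting of higher-order terms (Feuerverger and Hall, 1999), multiple block sizes (Zou, Volgushev and Bücher, 2021) and a total variation penalty (de Castro and Gamboa, 2012). The contribution here is formula (1.2), together with its proof and its statistical consequences.

The results determine exponents. They do not give the $n^{o(1)}$ factors or a limit distribution, and we make no claim about performance in small samples. Also, (1.1) is weaker than the power-law model, but it does not follow from second-order regular variation alone.

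The theory is developed in three steps. Section 2 solves a deterministic extrapolation problem. Section 3 applies the solution to block maxima of a stationary time series. Section 4 derives lower bounds from independent samples and treats adaptation. Examples are worked out in Section 5. Proofs are given in Appendix A and auxiliary results in Appendix B.

## 2. Extrapolation of return level curves

Throughout, $\tau\in(0,\infty)$, and $\Sigma\subset\{\operatorname{Re}z\ge0\}$ is compact, contains $0$ and is symmetric under conjugation. We write $L=\log n$. The return periods $T=T_n\ge n$ are integers with $\log T/L\to c\in[1,\infty)$.

### 2.1. The exponent

Put
$$\Pi=\{\operatorname{Re}s>-1/2\},\qquad \Sigma^+=\Sigma\cup\{\operatorname{Re}s\ge\tau\}.$$
For $s\in\Pi$, let $\omega(s)$ be the probability that planar Brownian motion started at $s$ reaches $\partial\Pi$ without having visited $\Sigma^+$ at a positive time. Put $\omega=1$ outside $\Pi$. The function $\omega$ is subharmonic on $\Pi$, upper semicontinuous on $\mathbb C$ and continuous outside $\Sigma$. Define
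$$u(s)=c\operatorname{Re}s+\tfrac12\omega(s),\qquad \kappa(c)=\inf_J\max_{s\in J}u(s),$$
where $J$ ranges over the paths from $\partial\Pi$ to $\Sigma^+$. The exponent depends on the model only through $\Sigma^+$, and it cannot increase when $\Sigma^+$ grows.

**Lemma 2.1 (Separating cycles).** *We have $0\le\kappa(c)\le\tau/(2\tau+1)$. For every $a<\kappa(c)$, there is a polygonal cycle $\Gamma$ in $\mathbb C\setminus\Sigma$ that winds once around every point of $\Sigma$ and on which $u>a$.*

### 2.2. Stability and least favourable curves

Let $\Theta$ be the set of pairs $\vartheta=(\beta,\nu)$, where $\beta\in\mathbb R$ and $\nu$ is a conjugate-symmetric complex measure on $\Sigma$. Put $|\vartheta|=|\beta|+\|\nu\|_{\mathrm{TV}}$ and
$$h_\vartheta(r)=\beta+\int_\Sigma\frac{1-r^{-z}}{z}\,\nu(dz),\qquad r\ge1.$$
The integrand is read as $\log r$ at $z=0$, and it is always at most $\log r$ in modulus. Further, define
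$$\sigma_r=r^{-\tau}+\sqrt{r/n},\qquad \|\vartheta\|_n=|\vartheta|+\sum_{r=1}^n\frac{|h_\vartheta(r)|}{r\sigma_r}.$$
The two terms in $\sigma_r$ will be the model error and the sampling error at block size $r$. The next theorem determines how large a curve can be at $T$ if it is within these errors of zero on $1,\dots,n$.

**Theorem 2.2 (Extrapolation).**

*(i) If $a<\kappa(c)$, then for all large $n$,*
$$|h_\vartheta(T)|\le n^{-a}\|\vartheta\|_n\qquad\text{for all }\vartheta\in\Theta.$$

*(ii) If $a>\kappa(c)$, then for all large $n$ there is a finite sum $g(t)=\sum_j\operatorname{Re}(\lambda_je^{-s_jt})$, with $\lambda_j\in\mathbb C$ and $s_j\in\Sigma^+$, such that*
$$\sum_j|\lambda_j||1+s_j|^2\le1,\qquad |g(t)|+|g'(t)|\le L^{-1}e^{(t-L)/2}\quad(t\ge0),\qquad g(\log T)\ge n^{-a}.$$

## 3. Block maxima of a stationary time series

Let $(\xi_t)_{t\in\mathbb Z}$ be strictly stationary, and suppose that $\xi_1,\dots,\xi_n$ are observed. Put
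$$M_{r,i}=\max(\xi_{(i-1)r+1},\dots,\xi_{ir}),\qquad M_r=M_{r,1}.$$
Let $Q_r$ be the left-continuous quantile function of $\log(M_r\vee1)$. The left truncation only serves to make the logarithm well defined. The *return level* $R(r)$ is given by
$$\log R(r)=Q_r(e^{-1}).$$
Apart from the truncation, $R(r)$ is the scale parameter of $M_r$ if $M_r$ is Fréchet distributed. For independent data with distribution function $F$, it is the quantile of $F$ at $e^{-1/r}\approx1-1/r$.

Fix a constant $K\ge5$. The first condition concerns the curve to be estimated. Effects of serial dependence at the edges of the blocks are part of this curve and need no separate assumption.

**Condition 3.1 (Spectrum).** There is $\vartheta\in\Theta$ with $|\vartheta|\le K$ such that $|\log R(r)-h_\vartheta(r)|\le Kr^{-\tau}$ for all integers $r\ge1$.

The second condition allows a quantile of $M_r$ to be estimated at the usual rate.

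**Condition 3.2 (Spread).** For all integers $r\ge1$ and all $p\in[1/4,1/2]$,
$$|Q_r(p)-Q_r(e^{-1})|\le K\big(|p-e^{-1}|+r^{-\tau}\big).$$

Finally, let $\alpha(\ell)$ be the strong mixing coefficient between $(\xi_t)_{t\le0}$ and $(\xi_t)_{t\ge\ell}$.

**Condition 3.3 (Mixing).** We have $\alpha(\ell)\le K\ell^{-2\tau/(2\tau+1)}$ for all $\ell\ge1$.

The power is smaller than one, so the coefficients need not be summable. Let $\mathcal P=\mathcal P(\Sigma,\tau,K)$ be the class of laws of stationary series that satisfy the three conditions.

For $1\le r\le n$, let $Y_r$ be the empirical $e^{-1}$-quantile of $\log(M_{r,i}\vee1)$, $i\le\lfloor n/r\rfloor$, capped at $L^2$. Consider the convex criterion
$$\Delta_n(\vartheta)=\sum_{r=1}^n\frac{|Y_r-h_\vartheta(r)|}{r\sigma_r}+|\vartheta|.\tag{3.1}$$
Let $\hat\vartheta=(\hat\beta,\hat\nu)$ minimize it up to an additive error of one. The choice can be made measurably, from a countable family with finitely supported measures. The estimator is
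$$\hat R(T)=\exp h_{\hat\vartheta}(T).$$
The fit does not depend on $T$ or $K$, and no block size has to be selected.

**Theorem 3.4 (Upper bound).** *For every $a<\kappa(c)$,*
$$\sup_{P\in\mathcal P}P\big(|\log\hat R(T)-\log R(T)|>n^{-a}\big)\to0,\qquad n\to\infty.$$

## 4. Lower bounds from independent samples, and adaptation

In this section, an estimator is any measurable function of the whole record $\xi_1,\dots,\xi_n$.

**Theorem 4.1 (Lower bound).** *For every $a>\kappa(c)$,*
$$\liminf_{n\to\infty}\ \inf_{\tilde R}\ \sup_{P}P\big(|\log\tilde R-\log R(T)|>n^{-a}\big)\ge\tfrac12,$$
*where the supremum is over the laws in $\mathcal P$ under which the $\xi_t$ are independent.*

Under Condition 3.1, we have $\log R(r)/\log r\to\gamma:=\nu(\{0\})$. In the Fréchet domain of attraction, $\gamma$ is the reciprocal of the tail index. The same fit estimates it optimally.

**Addendum 4.2.** *Suppose that $0$ is an isolated point of $\Sigma$. Then Theorems 3.4 and 4.1 also hold for the estimation of $\gamma$, with estimator $\hat\nu(\{0\})$ and with $\omega(0)/2$ in place of $\kappa(c)$.*

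Next, suppose that the true model is one of $\mathcal P_i=\mathcal P(\Sigma_i,\tau_i,K)$, $i=1,\dots,m$. Call $(e_1,\dots,e_m)$ *attainable* if a single sequence of estimators satisfies the conclusion of Theorem 3.4 on $\mathcal P_i$ for every $i$ and every $a<e_i$. Let $\kappa_{ij}(c)$ be the exponent associated with $\Sigma_i\cup\Sigma_j$ and $\tau_i\wedge\tau_j$.

**Theorem 4.3 (Adaptation).** *The vector $(e_1,\dots,e_m)$ is attainable if and only if*
$$\min(e_i,e_j)\le\kappa_{ij}(c)\qquad\text{for all }i,j.\tag{4.1}$$
*In that case, it is attained by an estimator based on block maxima.*

**Remark 4.4 (Nested models).** If the sets $\Sigma_i^+$ are nested, then $e_i=\kappa_{ii}(c)$ satisfies (4.1). For instance, one estimator attains the Hall–Welsh exponent $\tau/(2\tau+1)$ when $\Sigma=\{0\}$ and the optimal exponent when $\Sigma=[0,\tau]$. Guarding against slowly varying terms therefore costs nothing in the exponent when they are absent.

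**Remark 4.5 (Known tail index).** Suppose that $\Sigma$ meets the imaginary axis only at zero. The laws constructed for Theorem 4.1 are then attracted to the Fréchet distribution with shape parameter one. Hence knowing the tail index does not improve the exponent for return levels.

## 5. Examples

### 5.1. Values of the exponent

**Proposition 5.1.**

*(i) We have $\kappa(c)=\tau/(2\tau+1)$ if and only if $\Sigma\cap\{\operatorname{Re}s<\tau\}$ has logarithmic capacity zero.*

*(ii) If $\Sigma$ is real, then $\kappa(c)=\max_{-1/2\le x\le0}\{cx+\omega(x)/2\}$.*

*(iii) If $\Sigma=[0,\tau]$ and $\phi=\pi/(4\tau+2)$, then*
$$\kappa(c)=\max_{-1/2\le x\le0}\Big\{cx+\frac1\pi\arccos\frac{\sin((2x+1)\phi)}{\sin\phi}\Big\}>0.\tag{5.1}$$
*Every real spectrum has at least this exponent.*

*(iv) For every $c>1$ there is $b>0$ such that $\kappa(c)=0$ whenever $\Sigma\supset[-\mathrm ib,\mathrm ib]$.*

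For $\tau=1$, formula (5.1) gives $\kappa(1)\approx0.098$ and $\kappa(2)\approx0.047$, compared with $1/3$ in the power-law model. The exponents are small, but Theorem 4.1 shows that they cannot be improved.

**Remark 5.2 (Block maxima versus thresholds).** Suppose that the data are independent and that the $(1-1/r)$-quantile is $Cr^\gamma\{1+O(r^{-\tau})\}$, with $\gamma>0$ and $\tau>1$. The standard block maxima estimators are then typically limited to the rate $n^{-1/3}$, and threshold methods are faster (Bücher and Zhou, 2021). In our terms, passing from $1-F$ to $-\log F$ only adds the exponents $1,\dots,\lfloor\tau\rfloor$ to the spectrum. By (i), block maxima still attain the exponent $\tau/(2\tau+1)$.

**Remark 5.3 (Return levels can be easier than the tail index).** Take $\Sigma=\{0\}\cup[\rho,\tau]$. As $\rho\downarrow0$, we have $\omega(0)\to0$, because Brownian motion started at zero immediately meets $(0,\tau]$. On the other hand, $\kappa(c)$ stays above (5.1). For small $\rho$, the level $R(T)$ can therefore be estimated polynomially faster than $\gamma$.

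### 5.2. Verification of the conditions

Say that a distribution function $F$ has *spectrum $\Sigma$ to order $\tau$* if, for some $\vartheta\in\Theta$,
$$\log F^{\leftarrow}(e^{-1/r})=h_\vartheta(r)+O(r^{-\tau})$$
as $r\to\infty$ through the reals.

**Lemma 5.4 (Marginal laws).** *The normal, lognormal, gamma, Weibull and log-gamma laws have spectrum $[0,\tau]$ to order $\tau$, for every $\tau>0$.*

**Lemma 5.5 (Time series).** *Let $F$ have spectrum $\Sigma$ to order $\tau$. Then Conditions 3.1 and 3.2 hold for some $K$ in each of the following cases.*

*(i) The $\xi_t$ are independent with law $F$.*

*(ii) We have $\xi_t=F^{\leftarrow}(\Phi(Z_t))$, where $(Z_t)$ is a stationary Gaussian ARMA process with standard normal margins $\Phi$. Its autocorrelations at nonzero lags are at most $\delta$ in modulus, and $\tau<(1-\delta)/(1+\delta)$.*

*(iii) We have $\xi_t=\sum_{j\ge0}\psi_jZ_{t-j}$, with independent and identically distributed $Z_t$ and geometrically decaying $\psi_j$. The variable $\sup_j\psi_jZ_0$ has law $F$. Both $1-F(x)$ and $P(|Z_0|>x)$ equal $x^{-\alpha_0+o(1)}$ for some $\alpha_0>0$, and $\tau<1/(2\alpha_0+1)$.*

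Condition 3.3 holds in (i), and also in (ii), since Gaussian ARMA processes are geometrically mixing. In (iii) it holds for moving averages of finite order and must otherwise be checked separately. Case (iii) concerns a model class for which Bücher and Segers (2018a) left their bias condition unverified. The present approach needs only the order of the approximation error, and not its limit.

## Appendix A: Proofs

The letter $C$ denotes constants that do not depend on $n$ or on $P\in\mathcal P$. The facts (B1)–(B3) are stated in Appendix B.

### A.1. Proofs for Section 2

Let $\omega_0$ and $u_0$ be the functions $\omega$ and $u$ for $\Sigma=\{0\}$. Brownian motion does not hit points, so
$$\omega_0(s)=\min\{1,(\tau-\operatorname{Re}s)_+/(\tau+1/2)\}.$$
Thus $u_0$ is a strictly increasing function of $\operatorname{Re}s$, with $u_0(0)=\tau/(2\tau+1)$, and $u\le u_0$. The difference $\omega_0-\omega$ is at most the probability of meeting $\Sigma$ before leaving the strip $-1/2<\operatorname{Re}s<\tau$. It therefore tends to zero uniformly as $|\operatorname{Im}s|\to\infty$.

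**Proof of Lemma 2.1.** The path $[-1/2,0]$ gives the upper bound on $\kappa=\kappa(c)$. The lower bound holds because $u\ge0$ on $\Sigma^+$. If $\kappa=0$, take for $\Gamma$ the boundary of a rectangle around $\Sigma$ whose left side is close to the imaginary axis.

Otherwise, we may assume that $a>0$, and we choose $a'\in(a,\kappa)$. Let $D$ be the component of the open set $\{u<a'\}$ that contains $\mathbb C\setminus\Pi$. We claim that $\bar D\cap\Sigma=\emptyset$. Indeed, a point $z$ in this intersection would satisfy $u(z)\le a'$ by (B2). For $a''\in(a',\kappa)$, it would lie in the same component of $\{u<a''\}$ as $\partial\Pi$. This contradicts the definition of $\kappa$.

Take a closed rectangle $S$ with $\Sigma$ in its interior, its left side in $\mathbb C\setminus\Pi$ and its right side in $\{\operatorname{Re}s\ge\tau\}$. Make it so tall that $u_0-u<a'-a$ on the horizontal sides. If a point on a horizontal side has $u\le a$, then $u\le u_0<a'$ along the ray to its left, so the point belongs to $D$. The left side lies in $D$, and $u\ge\tau>a$ on the right side. Finally, $u\ge a'$ on $\partial D$.

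It follows that $u>a$ on the boundary of the compact set $S\setminus D$, which contains $\Sigma$ in its interior. By continuity, $u>a$ near that boundary. The boundary of the union of all squares of a fine grid that meet $S\setminus D$ is the required cycle. ∎

**Proof of Theorem 2.2(i).** Assume that $\|\vartheta\|_n\le1$. Write $h=h_\vartheta$ and $N=n^{1/(2\tau+1)}$, and consider the Dirichlet series
$$G(s)=\sum_{r>N}h(r)r^{s-1},\qquad\operatorname{Re}s<0.$$

*Step 1: $G$ is small outside $\Pi$.* For $N<r\le n$ we have $\sigma_r\le2\sqrt{r/n}$. For $r>n$ we use $|h(r)|\le1+\log r$. Hence
$$|G(s)|\le\sum_{r>N}|h(r)|r^{-3/2}\le CLn^{-1/2},\qquad\operatorname{Re}s\le-1/2.\tag{A.1}$$

*Step 2: continuation.* Let $\zeta$ be the Riemann zeta function. The function $Z(w)=\zeta(1+w)-1/w$ is entire, and $Z$ and $Z'$ grow at most polynomially in vertical strips. Summing over all $r\ge1$ and subtracting the terms with $r\le N$ gives
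$$G(s)=-\frac\beta s+\int_\Sigma\frac{\nu(dz)}{s(s-z)}+E(s)-\sum_{r\le N}h(r)r^{s-1},\tag{A.2}$$
where
$$E(s)=\beta Z(-s)+\int_\Sigma\frac{Z(-s)-Z(z-s)}{z}\,\nu(dz).$$
The function $E$ is entire, with polynomial bounds in vertical strips that are uniform in $|\vartheta|\le1$. So (A.2) continues $G$ holomorphically to $\mathbb C\setminus\Sigma$. For $r\le N$ we have $\sigma_r\le2r^{-\tau}$, so the finite sum is at most $2N^{(\operatorname{Re}s-\tau)_+}$ in modulus.

*Step 3: interpolation.* For small $\delta>0$, let $\omega_\delta$ be defined like $\omega$, with $\Sigma$ replaced by its closed $\delta$-neighbourhood. Choose an integer $p$ such that $G(s)/(1+s)^p$ is bounded by a constant $C_\delta$ on
$$\{-1/2\le\operatorname{Re}s\le\tau,\ \operatorname{dist}(s,\Sigma)\ge\delta\}.$$
On this set, (A.1) and the two-constants theorem give
$$|G(s)|\le C_\delta L|1+s|^pn^{-\omega_\delta(s)/2}.$$
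A Brownian path that starts outside $\Sigma$ and reaches $\partial\Pi$ without meeting $\Sigma^+$ stays at a positive distance from $\Sigma$. Hence $\omega_\delta\uparrow\omega$ outside $\Sigma$ as $\delta\downarrow0$. By Dini's theorem, the convergence is uniform on compact sets. Together with (A.1), this shows that
$$|G(s)|\le n^{-\omega(s)/2+o(1)},\tag{A.3}$$
uniformly in $\vartheta$ and on compact subsets of $\{\operatorname{Re}s\le\tau\}\setminus\Sigma$.

*Step 4: inversion.* Choose $a'\in(a,\kappa(c))$ and a cycle $\Gamma$ as in Lemma 2.1 on which $u>a'$. By (A.2) and the residue theorem,
$$h(T)=-\frac1{2\pi\mathrm i}\oint_\Gamma T^{-s}G(s)\,ds.$$
Where $\operatorname{Re}s\le\tau$, the integrand is at most $n^{-u(s)+o(1)}\le n^{-a'+o(1)}$ by (A.3). Where $x=\operatorname{Re}s>\tau$, it is at most $CT^{-x}N^{x-\tau}\le Cn^{-\tau}$. Since $\tau>\kappa(c)$, the claim follows. ∎

**Proof of Theorem 2.2(ii).** Suppose that the claim fails for infinitely many $n$, and restrict attention to those $n$.

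*Step 1: duality.* Let $\mathcal V$ be the real vector space of finite sums as in the statement. For $g\in\mathcal V$, let $p_1(g)$ be the infimum of $\sum_j|\lambda_j||1+s_j|^2$ over all representations. Let $\mathcal X\supset\mathcal V$ be the space of real $C^1$ functions on $[0,\infty)$ with finite norm
$$p_2(g)=Ln^{1/2}\sup_{t\ge0}e^{-t/2}\{|g(t)|+|g'(t)|\}.$$
By assumption and homogeneity, $|g(\log T)|\le n^{-a}\{p_1(g)+p_2(g)\}$ on $\mathcal V$. By the Hahn–Banach theorem, the functional $(g,g)\mapsto g(\log T)$ extends to $\mathcal V\times\mathcal X$ with the corresponding bound. Its restriction $\Lambda$ to the second factor satisfies
$$|\Lambda g|\le n^{-a}p_2(g)\ \text{ on }\mathcal X,\qquad|\Lambda g-g(\log T)|\le n^{-a}p_1(g)\ \text{ on }\mathcal V.$$
Extend $\Lambda$ complex-linearly, and put
$$A(s)=\Lambda(t\mapsto e^{-st}),\qquad B(s)=A(s)-T^{-s}.$$
Both functions are holomorphic on $\Pi$, and
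$$|A(s)|\le Ln^{1/2-a}(1+|s|)\ \text{ on }\Pi,\qquad|B(s)|\le n^{-a}|1+s|^2\ \text{ on }\Sigma^+.\tag{A.4}$$
For large $n$, we also have $|B(s)|\le n^c|1+s|^2$ on $\Pi$. Hence (B1) gives
$$|B(s)|\le|1+s|^2\,n^{-a+(a+c)\omega(s)},\qquad s\in\Pi.\tag{A.5}$$

*Step 2: a function that obeys both bounds.* The first bound in (A.4) concerns $A$ and the second concerns $B$. Their difference $T^{-s}$ is annihilated by $d/ds+\log T$, so
$$W:=A'+(\log T)A=B'+(\log T)B.$$
Consider the subharmonic functions
$$v_n(s)=a+L^{-1}\log\big|W(s)/(1+s)^2\big|.$$
By Cauchy's estimate for $A'$ and (A.4), they are locally uniformly bounded above on $\Pi$, and $\limsup v_n\le1/2$. By Cauchy's estimate for $B'$ on arbitrarily small discs, (A.5) and the upper semicontinuity of $\omega$, we also have $\limsup v_n\le(a+c)\omega$.

Both bounds pass to the upper semicontinuous regularization $v$ of $\limsup v_n$, which is subharmonic by (B3). In particular, $v\le0$ wherever $\omega=0$. A second application of (B1) yields
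$$v\le\omega/2\quad\text{on }\Pi.\tag{A.6}$$

*Step 3: crossing the pass.* Choose $a'\in(\kappa(c),a)$ and a path in the open set $\{u<a'\}$ from $\partial\Pi$ to a point $z\in\Sigma^+$. We may take it to be polygonal. Discard an initial piece, so that the path lies in $\Pi$ and starts at a point $s_0$ with $c\operatorname{Re}s_0+1/2<a$. This is possible because $(1-c)/2\le0<a$.

Put $f(s)=T^sA(s)$, so that $f'(s)=T^sW(s)$. By (A.6), we have $\limsup v_n(s)+c\operatorname{Re}s\le a'$ on $\Pi\cap\{u<a'\}$. Hence (B3) gives
$$|f'|\le n^{a'-a+o(1)}\to0$$
uniformly on the path, and so $f(z)-f(s_0)\to0$. On the other hand, (A.4) gives
$$|f(s_0)|\le n^{c\operatorname{Re}s_0+1/2-a+o(1)}\to0,\qquad|f(z)-1|\le n^{c\operatorname{Re}z-a+o(1)}\to0,$$
where we used $c\operatorname{Re}z\le u(z)<a$. This is a contradiction. ∎

### A.2. Proofs for Section 3

**Lemma A.1 (Empirical return levels).** *For large $n$, we have $\mathbb E|Y_r-\log R(r)|\le CL^2\sigma_r$ for all $r\le n$ and all $P\in\mathcal P$.*

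**Proof.** Put $k=\lfloor n/r\rfloor\ge n/(2r)$ and $b=2\tau/(2\tau+1)<1$. For any Borel set $I$, Condition 3.3 gives
$$\operatorname{Var}\Big(\frac1k\sum_{i=1}^k\mathbf 1(M_{r,i}\in I)\Big)\le\frac1k\Big(1+2\sum_{j=1}^k\alpha(jr)\Big)\le C\Big(\frac rn+n^{-b}\Big)\le C\sigma_r^2.$$
The last step uses $n^{-b/2}\le\max(r^{-\tau},\sqrt{r/n})$.

Let $0<\delta\le1/10$. If the empirical quantile exceeds $Q_r(e^{-1}+\delta)$, then the empirical and true distribution functions differ by at least $\delta$ at that point. If it is smaller than $Q_r(e^{-1}-\delta)$, the same is true of their left limits there.

For large $n$, we have $\log R(r)\in[0,L^2]$ for all $r\le n$. The cap then only reduces the error, and it makes the error at most $L^2$. By Chebyshev's inequality and Condition 3.2,
$$P\big(|Y_r-\log R(r)|>K(\delta+r^{-\tau})\big)\le\min(1,C\sigma_r^2/\delta^2).$$
Integrating over $\delta$ bounds the expectation by $Kr^{-\tau}+C\sigma_r+CL^2\sigma_r^2$. Since $\sigma_r\le2$, the claim follows. ∎

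**Proof of Theorem 3.4.** Let $\vartheta$ be as in Condition 3.1. By Lemma A.1, $\mathbb E\Delta_n(\vartheta)\le CL^3$. Hence, with probability at least $1-C/L$,
$$\Delta_n(\vartheta)\le L^4,\qquad\Delta_n(\hat\vartheta)\le L^4+1.\tag{A.7}$$
On this event, $\|\hat\vartheta-\vartheta\|_n\le2L^4+1$ by the triangle inequality. For $a'\in(a,\kappa(c))$, Theorem 2.2(i) gives
$$|\log\hat R(T)-\log R(T)|\le(2L^4+1)n^{-a'}+Kn^{-\tau}.$$
This is at most $n^{-a}$ for large $n$. ∎

### A.3. Proofs for Section 4

**Lemma A.2 (Indistinguishable laws).** *Consider two models $\mathcal P_1$ and $\mathcal P_2$, possibly equal, and let $a>\kappa_{12}(c)$. There are $\varepsilon>0$ and, for large $n$, laws $P_1\in\mathcal P_1$ and $P_2\in\mathcal P_2$ of independent sequences with two properties. Their values of $\log R(T)$ differ by at least $\varepsilon n^{-a}$. The total variation distance between the laws of $(\xi_1,\dots,\xi_n)$ tends to zero.*

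**Proof.** Take $g$ from Theorem 2.2(ii) for the set $\Sigma_1^+\cup\Sigma_2^+$. Split its terms so that $g=g_2-g_1$, with the exponents of $g_i$ in $\Sigma_i^+$. Each $g_i$ and its first two derivatives are bounded by one on $[0,\infty)$.

Let $\chi:\mathbb R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Put
$$H_i(t)=t+\varepsilon\chi(t)g_i(t).$$
For a small fixed $\varepsilon$, these functions satisfy the assumptions of Lemma B.1. Under $P_i$, let the variables $\log\xi_t$ be independent copies of $H_i(V)$, where $V$ is standard Gumbel. Lemma B.1 gives the claim about total variation. Moreover,
$$Q_r(p)=H_i\big(\log r-\log(-\log p)\big)\vee0,\qquad\log R(r)=H_i(\log r).$$
The two values of $\log R(T)$ thus differ by $\varepsilon g(\log T)\ge\varepsilon n^{-a}$.

It remains to check that $P_i\in\mathcal P_i$. Condition 3.3 is trivial. Condition 3.2 holds because $H_i'\le3/2$ and $1/(p|\log p|)\le3$ on $[1/4,1/2]$.

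For Condition 3.1, the term $\log r$ corresponds to a unit atom at zero. For $z\in\Sigma_i$, write
$$r^{-z}=1-z\,\frac{1-r^{-z}}z.\tag{A.8}$$
The terms of $\varepsilon g_i$ with exponents in $\Sigma_i$ therefore add at most $2\varepsilon$ to $|\vartheta|$. The other terms sum to at most $\varepsilon r^{-\tau_i}$. The cutoff changes only the values at $r=1,2$, by at most $\varepsilon$. So the condition holds if $\varepsilon\le2^{-\tau_i}$. ∎

**Proof of Theorem 4.1.** Apply Lemma A.2 with $\mathcal P_1=\mathcal P_2=\mathcal P$ and an exponent $a'\in(\kappa(c),a)$. For large $n$, an estimate cannot be within $n^{-a}$ of both values of $\log R(T)$. The two error probabilities therefore sum to at least $1-o(1)$. ∎

**Proof of Addendum 4.2.** Since $0$ is isolated and points are not hit, $\omega$ is continuous at $0$. By (A.2),
$$\nu(\{0\})=\frac1{2\pi\mathrm i}\oint sG(s)\,ds$$
over any small circle around zero. By (A.3), for $a<\omega(0)/2$ and large $n$, we have $|\nu(\{0\})|\le n^{-a}\|\vartheta\|_n$. The upper bound now follows from (A.7).

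For the lower bound, let $a>\omega(0)/2$ and repeat Step 1 of the proof of Theorem 2.2(ii) with two changes. Add the function $t\mapsto t$ to $\mathcal V$, with weight one in $p_1$. Replace $g(\log T)$ by the coefficient of $t$ in $g$.

If no suitable $g$ exists, we obtain a function $A$ that satisfies the first bound in (A.4), together with
$$|A(s)|\le n^{-a}|1+s|^2\ \text{ on }\Sigma^+,\qquad|A'(0)+1|\le n^{-a}.$$
By (B1), $A\to0$ uniformly near zero. Hence $A'(0)\to0$, a contradiction. The construction in Lemma A.2 applies to the resulting $g$, and gives two laws whose values of $\gamma$ differ by at least $\varepsilon n^{-a}$. Conclude as for Theorem 4.1. ∎

**Proof of Theorem 4.3.** If (4.1) fails for a pair $i,j$, apply Lemma A.2 with $\kappa_{ij}(c)<a<\min(e_i,e_j)$. No estimator can have error $o(n^{-a})$ with probability tending to one under both laws. So the vector is not attainable.

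Conversely, assume (4.1), and order the models so that $e_1\ge\dots\ge e_m$. Fit each model by (3.1). Use the first one whose fitted criterion is at most $L^4+1$, or the last one if there is none.

Suppose that $P\in\mathcal P_j$, with parameter $\vartheta$. On the event (A.7) for model $j$, the selected index $i$ satisfies $i\le j$. The difference $\hat\vartheta_i-\vartheta$ has spectrum in $\Sigma_i\cup\Sigma_j$. Its norm $\|\cdot\|_n$ for the remainder exponent $\tau_i\wedge\tau_j$ is at most $2L^4+1$, since lowering $\tau$ increases every $\sigma_r$. By Theorem 2.2(i), the error is at most $n^{-\kappa_{ij}(c)+o(1)}$. Finally, $\kappa_{ij}(c)\ge\min(e_i,e_j)=e_j$. ∎

### A.4. Proofs for Section 5

**Proof of Proposition 5.1.** (i) If the capacity is zero, the set is not hit, so $u=u_0$. Then $u\ge\tau/(2\tau+1)$ on $\Sigma^+$, which gives equality. Otherwise, Brownian motion started at zero has positive probability of meeting the set and then leaving the strip on the left. Thus $u(0)<u_0(0)$. Also $u(x)\le u_0(x)<u_0(0)$ for $x<0$. Since $u$ attains its maximum on $[-1/2,0]$, we get $\kappa(c)<u_0(0)$.

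(ii) We have $\omega(x+\mathrm iy)\ge\omega(x)$. To see this, give two Brownian motions the same real part, and couple the absolute values of their imaginary parts monotonically. Whenever the motion from $x+\mathrm iy$ is in the real set $\Sigma$, so is the motion from $x$. Every admissible path crosses each line $\operatorname{Re}s=x$ with $-1/2\le x\le0$. The path $[-1/2,0]$ is therefore optimal.

(iii) The function $s\mapsto\sin((2s+1)\phi)/\sin\phi$ maps $\Pi\setminus\Sigma^+$ conformally onto the right half-plane slit along $[1,\infty)$. It sends $\partial\Pi$ to the imaginary axis, whose harmonic measure in the image is $(2/\pi)\operatorname{Re}\arccos$. Now (5.1) follows from (ii). The maximum is positive because $\omega(x)$ is of order $\sqrt{|x|}$ as $x\uparrow0$. The last claim follows from monotonicity in $\Sigma^+$.

(iv) Let $-1/2\le x\le0$. The probability of reaching $\partial\Pi$ from $x$ before the imaginary axis is $2|x|$. The probability of leaving the rectangle $[-1/2,0]\times[-b,b]$ through a horizontal side is
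$$\sum_{k\text{ odd}}\frac{4\sin(2\pi k|x|)}{\pi k\cosh(2\pi kb)}\le8|x|\sum_{k\ge1}\frac1{\cosh(2\pi kb)}.$$
The sum of the two probabilities bounds $\omega(x)$. For large $b$, we get $\omega(x)\le2c|x|$, so that $u\le0$ on $[-1/2,0]$. ∎

**Proof of Lemma 5.4.** Put $q(t)=\log F^{\leftarrow}(1-e^{-t})$. For each of the five families and large $t$, we can express $q(t)$ through the solution $y=y(t)$ of
$$C_0\int_y^\infty x^{b-1}e^{-x}\,dx=e^{-t},$$
with suitable $b,C_0>0$. For constants $m$ and $d$, we have:

- $q=m+d\log y$ for the gamma and Weibull laws;
- $q=\log(m+d\sqrt y)$ for the normal law;
- $q=m+d\sqrt y$ for the lognormal law;
- $q=m+dy$ for the log-gamma law.

The integral equals $y^{b-1}e^{-y}I(y)$, where
$$I(y)=\int_0^\infty(1+x/y)^{b-1}e^{-x}\,dx=1+\frac{b-1}y+O(|y|^{-2})$$
is holomorphic for $|\arg y|<3\pi/4$. The equation becomes
$$y-(b-1)\log y-\log(C_0I(y))=t.$$
Apply Rouché's theorem on the disc $|y-t|\le|t|/2$. For $\operatorname{Re}t\ge t_0$ with $t_0$ large, it gives a unique solution $y(t)=t+O(\log|t|)$. This solution is holomorphic, and $y'=I(y)$. In all cases, it follows that
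$$q'(t)=c_0+c_1t^{-1/2}+c_2t^{-1}+O(|t|^{-5/4}),\qquad\operatorname{Re}t\ge t_0.$$

The three explicit terms are Laplace transforms. By Laplace inversion, the remainder is the transform of a function that is $O(e^{t_0z})$. Hence, for large $t$,
$$q'(t)=\int_{[0,\infty)}e^{-zt}\mu(dz),\qquad\text{with }\int e^{-(t_0+1)z}|\mu|(dz)<\infty.$$
Integrating in $t$ and splitting $\mu$ at $\tau$ shows that $q(t)=h_\vartheta(e^t)+O(e^{-\tau t})$, with spectrum $[0,\tau]$. By (A.8), each function $e^{-jt}q^{(k)}(t)$ with $j,k\ge1$ has the same form.

Finally, $\log F^{\leftarrow}(\exp(-e^{-t}))=q(t+\eta(t))$, where $\eta$ is a convergent power series in $e^{-t}$ without constant term. A Taylor expansion of order $\lceil\tau\rceil$ completes the proof. ∎

**Proof of Lemma 5.5.** The function $t\mapsto h_\vartheta(e^t)$ is Lipschitz on $[0,\infty)$. It therefore suffices to show that
$$Q_r(p)=h_\vartheta(-r/\log p)+O(r^{-\tau}),\tag{A.9}$$
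uniformly in $p\in[1/4,1/2]$. Small values of $r$ are covered by enlarging $K$.

(i) Here (A.9) holds by definition, uniformly for $p$ in any compact subset of $(0,1)$.

(ii) Let $\varrho_j$ be the autocorrelations. The normal comparison lemma (Leadbetter, Lindgren and Rootzén, 1983, Section 4.2) states that
$$\Big|P\big(\max_{t\le r}Z_t\le x\big)-\Phi(x)^r\Big|\le Cr\sum_{j=1}^r|\varrho_j|e^{-x^2/(1+|\varrho_j|)}.$$
If $\Phi(x)^r$ stays in a compact subset of $(0,1)$, then $e^{-x^2/2}=r^{-1+o(1)}$, and the bound is $O(r^{-\tau})$. So $Q_r(p)$ lies between the quantiles of case (i) at the levels $p\pm Cr^{-\tau}$. This gives (A.9).

(iii) Put $\ell=\lceil\log^2r\rceil$, $\tau_0=1/(2\alpha_0+1)$ and $x_r=r^{1/\alpha_0-\tau_0}$. Call an index $i\in(-\ell,r]$ *large* if $|Z_i|>x_r$. Consider the event on which:

- all large indices lie in $(\ell,r-\ell]$;
- any two large indices are more than $\ell$ apart;
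- $\sum_{j\ge\ell}|\psi_jZ_{t-j}|\le1$ for all $1\le t\le r$.

An index is large with probability $r^{-(1+\tau_0)/2+o(1)}$. By union bounds, the first two requirements fail with probability at most $r^{-\tau_0+o(1)}$. By Markov's inequality for a moment of order below $\alpha_0\wedge1$, the third fails with probability smaller than any power of $r$.

Let $M_r^*=\max_{1\le i\le r}\sup_j\psi_jZ_i$, which has law $F^r$. On the event, each $\xi_t$ consists of at most one term with a large index, plus $O(x_r)$. Hence $M_r\le M_r^*+Cx_r$.

Conversely, suppose that $M_r^*$ is positive and attained at a large index $i$. Then $M_r^*=\psi_jZ_i$ for one of at most two fixed lags $j$, and $\xi_{i+j}\ge M_r^*-Cx_r$. In the remaining case, $M_r^*\le Cx_r$, while $\xi_1\ge-Cx_r$. So $|M_r-M_r^*|\le Cx_r$ on the event.

The relevant quantiles of $M_r^*$ equal $r^{1/\alpha_0+o(1)}$. An additive error $Cx_r$ thus changes their logarithms by $O(r^{-\tau})$. The exceptional event changes the quantile level by $O(r^{-\tau})$. Now (A.9) follows from (i). ∎

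## Appendix B: Auxiliary results

We use three classical facts from potential theory. The constant $-\infty$ is counted as subharmonic.

**(B1) Two-constants theorem.** Let $v$ be subharmonic on $\Pi$, with $v\le b$ for some $b\ge0$. If $v\le0$ at all points of $\Sigma^+$ where $\omega=0$, then $v\le b\omega$. This is the submean inequality for Brownian motion stopped on $\Sigma^+\cup\partial\Pi$. The remaining points of $\Sigma^+$ are irregular, so they form a polar set and are not hit. For these facts, and for the subharmonicity of $\omega$, see Port and Stone (1978).

**(B2) Connected sets are not thin.** Let $D\subset\mathbb C$ be connected with more than one point, and let $v$ be subharmonic near $z\in\bar D$. Then $v(z)=\limsup_{s\to z,\,s\in D\setminus\{z\}}v(s)$ (Ransford, 1995, Theorem 3.8.3).

**(B3) Hartogs' lemma.** Let $v_n$ be subharmonic and locally uniformly bounded above on an open set. Then the upper semicontinuous regularization of $\limsup v_n$ is subharmonic. If $\limsup v_n\le b$ everywhere, then $v_n\le b+o(1)$ uniformly on compact subsets (Ransford, 1995, Section 3.4).

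**Lemma B.1 (Perturbed Gumbel laws).** *Let $H_1$ and $H_2$ be $C^2$ functions, possibly depending on $n$, that equal the identity on $(-\infty,0]$. Suppose that $1/2\le H_i'\le3/2$ and $|H_i''|\le1$, and that $D=H_2-H_1$ satisfies*
$$|D(t)|+|D'(t)|\le L^{-1}e^{(t-L)/2},\qquad t\ge0.$$
*If $V$ is standard Gumbel, then the total variation distance between the laws of $n$ independent copies of $H_1(V)$ and of $H_2(V)$ tends to zero.*

**Proof.** After applying $H_1^{-1}$, we have to compare $V$ with $V+d(V)$, where $d(t)=H_1^{-1}(H_2(t))-t$. The function $d$ vanishes on $(-\infty,0]$, and $t+d(t)\ge0$ for $t\ge0$. Moreover, $|d|\le2|D|$ and $|d'|\le2|D'|+4|D|$. In particular, $|d|+|d'|\le6L^{-1/2}$ on $[0,L+\log L]$.

The Gumbel density $f$ satisfies $f(t)\le e^{-t}$ and $|(\log f)'(t)|\le1$ for $t\ge0$. After a change of variables, the squared Hellinger distance is
$$\int\Big(\sqrt{f(t)}-\sqrt{f(t+d(t))(1+d'(t))}\Big)^2dt.$$
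For large $n$, this is at most
$$C\int_0^{L+\log L}(d^2+d'^2)e^{-t}\,dt+2P(V>L+\log L-1)\le\frac C{nL}.$$
The squared Hellinger distance between the $n$-fold products is therefore $O(1/L)$. ∎
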